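# Minimax Estimation and Testing of Treatment Effects in Panel Data with Arbitrarily Weak Factors

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Gaussian panel model behind synthetic control methods. It has $N$ control units, $N_1$ treated units, $T$ periods before treatment, $T_1$ periods after it, and at most $r$ latent factors. We assume an overlap condition, but nothing about the strength of the factors. For every fixed $r$, we prove that the minimax rate for estimating or testing the average treatment effect, at unit noise level, is
$$
(N_1T_1)^{-1/2}\ \vee\ \big[(NT)^rN_1T_1\big]^{-1/(4r+2)}\ \vee\ (NT)^{-1/4}(N_1\wedge T_1)^{-1/(4r)} .
$$
The bounds are non-asymptotic and match up to constants. The first term is the rate of an oracle who knows the factors. It is attainable if and only if $N_1T_1\lesssim\sqrt{NT}$, and this criterion remains valid with no bound on the rank. When all four dimensions are comparable, the rate is $N^{-(r+1)/(2r+1)}$, although principal components can miss factors that create a bias of order $N^{-1/2}$. The method treats the control block as an operator observed with noise.

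## 1 Introduction

Let $N+N_1$ units be followed over $T+T_1$ periods, according to the model
$$
Y_{it}=\phi_i+\varphi_t+M_{it}+\tau_{it}\mathbf 1\{i>N,\ t>T\}+\sigma\zeta_{it}. \tag{1.1}
$$
The additive effects $\phi_i,\varphi_t$, the matrix $M$ and the treatment effects $\tau_{it}$ are *unknown*. The $\zeta_{it}$ are independent standard Gaussian variables, and the noise level $\sigma>0$ is *known*. The quantity of interest is
$$
\tau=\frac1{N_1T_1}\sum_{i>N,\ t>T}\tau_{it}.
$$

Model (1.1) describes a policy adopted by a group of units at a common date. If $M=0$, difference-in-differences estimates $\tau$ at the *oracle rate* $\sigma(N_1T_1)^{-1/2}$. Departures from parallel trends are usually modelled by $M_{it}=\langle\ell_i,f_t\rangle$, with loadings $\ell_i$ and factors $f_t$ in $\mathbb R^r$. This is the setting of interactive fixed effects [7] and synthetic control [1].

Most of the theory assumes that the non-zero singular values of $M$ stand well above the noise; see [3], [7], [8], and [22], where instance-wise optimality is proved in that regime. The assumption cannot be verified. A factor whose singular value is a small multiple of $\sigma(NT)^{1/4}$ is invisible to principal components [9], yet it can bias the estimate by order $\sigma(NT)^{-1/4}$.

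Several works dispense with this assumption.

- Nuclear norm methods [6], [18] have guarantees of order $(N\wedge T)^{-1/2}$, up to logarithms.
- Armstrong, Weidner and Zeleneev [5] reach $(N\wedge T)^{-1}$ for a regressor with enough variation that no low-rank matrix can absorb. Zhu [23] gives minimax results for such regressors and for a single missing entry. A block treatment indicator has rank one, so the regression results do not cover (1.1).
- Arkhangelsky et al. [4], see also [14], prove that synthetic difference-in-differences is asymptotically normal at the oracle rate. They allow serial correlation and approximate balance. Their conditions include $N\asymp T$ and $N_1T_1(N_1\vee T_1)\ln^2N=o(N)$.

The optimal rate for a block treatment with factors of arbitrary strength has, as far as we know, remained open. We determine it.

Our starting point is the work of Marteau and Sapatinas [17] on goodness-of-fit testing when the singular values of an operator are observed with noise; see [10], [15] for estimation. Their idea is that a candidate signal can be tested without knowing the operator. One accounts for the operator noise in proportion to the candidate, and one inverts only the observed singular values that exceed the noise. Conversely, a randomly drawn operator can conceal a change of signal.

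In (1.1), the control block plays the role of the operator and the synthetic control weights play the role of the signal. The singular vectors are now unknown, and those of weak factors cannot be estimated. Our main new step shows that a few noisy multiplications by the operator nevertheless produce a space of bounded dimension in which the test and the cut-off are together optimal.

Section 2 fixes the setting and states the results. Sections 3 and 4 contain the upper and lower bounds, Section 5 lists remaining questions, and Section 6 contains the proofs.

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $P_{\mathcal U}$ for the orthogonal projection onto $\mathcal U$. The symbols $\wedge$ and $\vee$ denote minimum and maximum, and $\lesssim$, $\asymp$ hide constants that do not depend on $N,T,N_1,T_1,\sigma$.

## 2 Minimax Inference on the Treatment Effect

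### 2.1 The Statistical Setting

Throughout, $1\le N_1\le N$, $1\le T_1\le T$ and $N,T\ge2$. We fix $\kappa\ge\sqrt2$ and $\alpha\in(0,1/2)$.

A rank bound alone does not identify $\tau$, since $M$ could be a multiple of the treatment indicator. We therefore assume that the treated units and periods can be synthesized from the others with dispersed weights.

**Definition 2.1.** For $r\in\{1,2,\dots,\infty\}$, let $\Theta_r$ be the set of parameters in (1.1) such that $\operatorname{rank}M\le r$ and there exist $\omega\in\mathbb R^N$, $\nu\in\mathbb R^T$ with
$$
\frac1{N_1}\sum_{i>N}M_{it}=\sum_{i\le N}\omega_iM_{it}\quad\forall t,\qquad
\frac1{T_1}\sum_{t>T}M_{it}=\sum_{t\le T}\nu_tM_{it}\quad\forall i, \tag{2.1}
$$
$$
\sum_i\omega_i=\sum_t\nu_t=1,\qquad \|\omega\|^2\le\kappa^2/N,\qquad\|\nu\|^2\le\kappa^2/T. \tag{2.2}
$$

The weights are unknown. Neither an upper nor a lower bound is placed on the singular values of $M$.

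**Remark 2.1.** This is an overlap condition. Let $M_{it}=\langle\ell_i,f_t\rangle$. Let $\bar\ell$ and $\Sigma$ be the empirical mean and covariance of the control loadings, with $\Sigma$ invertible, and let $\bar\ell+z$ be the mean treated loading. Then the weights $\omega_i=[1+(\ell_i-\bar\ell)^\top\Sigma^{-1}z]/N$ satisfy (2.1), sum to one, and have $N\|\omega\|^2=1+z^\top\Sigma^{-1}z$. The same holds for the periods. Thus bounded Mahalanobis distances suffice, and these do not change when a factor is weakened by rescaling.

Estimators and tests may be randomized.

**Definition 2.2.** The *minimax accuracy* $\mathrm{acc}_r$ is the infimum of those $\varrho>0$ for which some estimator satisfies $\sup_{\Theta_r}\mathbb P(|\hat\tau-\tau|>\varrho)\le\alpha$. The *minimax separation radius* $\mathrm{sep}_r$ is the infimum of those $\varrho>0$ for which some test of
$$
H_0:\tau=0\qquad\text{versus}\qquad H_1:|\tau|\ge\varrho
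$$
has both error probabilities at most $\alpha$, uniformly over $\Theta_r$.

Rejecting for large $|\hat\tau|$ shows that $\mathrm{sep}_r\le2\,\mathrm{acc}_r$.

### 2.2 Summary of the Results

For finite $r$, put
$$
\mathcal R_1=\frac1{\sqrt{N_1T_1}},\qquad
\mathcal R_2=\frac1{[(NT)^rN_1T_1]^{1/(4r+2)}},\qquad
\mathcal R_3=\frac1{(NT)^{1/4}(N_1\wedge T_1)^{1/(4r)}},
$$
and $\mathcal R=\mathcal R_1\vee\mathcal R_2\vee\mathcal R_3$.

**Theorem 2.1.**

*(i) If $r$ is finite and $N\wedge T\ge2r$, then*
$$
\frac{1-2\alpha}{8r^2}\,\sigma\mathcal R\ \le\ \mathrm{sep}_r\ \le\ 2\,\mathrm{acc}_r\ \le\ C(r,\alpha)\,\kappa^2\sigma\mathcal R .
$$

*(ii) With no bound on the rank,*
$$
\mathrm{acc}_\infty\le C(\alpha)\,\kappa^2\sigma\big[\mathcal R_1\vee(NT)^{-1/4}\big].
$$
*If moreover $N\wedge T\ge2\lceil\ln(NT)\rceil$, then, for some $c(\alpha)>0$,*
$$
\mathrm{sep}_\infty\ge c(\alpha)\,\sigma\big[\mathcal R_1\vee(NT)^{-1/4}\ln^{-2}(NT)\big].
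$$

**Corollary 2.1.** *For any $1\le r\le\infty$, along any sequence of designs, $\mathrm{acc}_r=O(\sigma\mathcal R_1)$ if and only if $N_1T_1=O(\sqrt{NT})$.*

Table 2.1 evaluates the rate in several designs.

| Design | Minimax rate divided by $\sigma$ |
|---|---|
| $N_1T_1\le\sqrt{NT}$ | $(N_1T_1)^{-1/2}$ |
| $N_1=1$ | $T_1^{-1/2}\vee(NT)^{-1/4}$ |
| $N_1\asymp N$, $T_1\asymp T$, $T\le N\le T^{1+1/r}$ | $(NT)^{-(r+1)/(4r+2)}$ |
| $N_1\asymp N$, $T_1\asymp T$, $N\ge T^{1+1/r}$ | $N^{-1/4}\,T^{-(r+1)/(4r)}$ |

*Table 2.1: Minimax rates with at most $r$ factors of arbitrary strength.*

When all four dimensions are comparable, the rate is $N^{-2/3}$ for one factor and $N^{-3/5}$ for two. It is polynomially faster than $N^{-1/2}$ for every fixed $r$, so undetectable factors can be partly corrected for. It is polynomially slower than the rate $N^{-1}$ obtained in [5] for generic regressors. The last row also gives uniform consistency in short panels, where bounds of order $(N\wedge T)^{-1/2}$ do not tend to zero.

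## 3 Upper Bounds on the Minimax Accuracy

### 3.1 Reduction to a Noisy Operator

Set $\Lambda=(NT)^{1/4}$, $\varepsilon_1=\sqrt{T/T_1}$ and $\varepsilon_2=\sqrt{N/N_1}$. Then $1\le\varepsilon_1\le\sqrt T$ and $1\le\varepsilon_2\le\sqrt N$. Consider the observations
$$
Z=B+\Xi,\qquad G=Bv+\varepsilon_1\xi,\qquad H=B^\top u+\varepsilon_2\eta. \tag{3.1}
$$
Here $B\in\mathbb R^{N\times T}$, $\|u\|\le1$, $\|v\|\le1$, and all entries of $\Xi,\xi,\eta$ are independent standard Gaussian variables. These are two inverse problems that share one noisy operator. The target is
$$
\psi=u^\top Bv .
$$
Let $\hat\tau_{\rm did}$ be the usual difference-in-differences of the four block averages of $Y$.

**Proposition 3.1.** *Let $m\ge1$. From $Y$ and auxiliary randomness one can construct $m$ independent triples distributed as (3.1), with a common $(B,u,v)$ and $\operatorname{rank}B\le\operatorname{rank}M$, such that*
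$$
\mathbb E\hat\tau_{\rm did}=\tau+\kappa^2\sigma\sqrt{\frac m{NT}}\;\psi,\qquad \operatorname{Var}\hat\tau_{\rm did}\le4\sigma^2\mathcal R_1^2 .
$$

The proof is in Section 6.2.1. Given an estimator $\hat\psi$, we estimate $\tau$ by
$$
\hat\tau=\hat\tau_{\rm did}-\kappa^2\sigma\sqrt{m/(NT)}\;\hat\psi. \tag{3.2}
$$
On the scale of $\psi$, the rate to be attained is
$$
\rho:=\sqrt{NT}\,\mathcal R=\varepsilon_1\varepsilon_2\ \vee\ \big[\varepsilon_1\varepsilon_2\Lambda^{2r}\big]^{\frac1{2r+1}}\ \vee\ \big[(\varepsilon_1\sqrt N\vee\varepsilon_2\sqrt T)\Lambda^{2r-2}\big]^{\frac1{2r}}. \tag{3.3}
$$

### 3.2 The Krylov Spectral Cut-Off Estimator

Take $m=2r+1$ copies $(Z_k,G_k,H_k)$, $0\le k\le2r$, and define
$$
d=r(2r+1)+1,\qquad\gamma=d\sqrt{40r/\alpha},\qquad K=2(2r+1)(2r+3),\qquad\Delta=\gamma K^2\rho .
$$

**Step 1: compression.** Start from $\mathcal U_0=\{0\}$ and $\mathcal V_0=\{0\}$. For $1\le k\le2r$, set
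$$
\mathcal U_k=\operatorname{span}(G_k)+Z_k\mathcal V_{k-1},\qquad
\mathcal V_k=\operatorname{span}(H_k)+Z_k^\top\mathcal U_{k-1}.
$$
Let $\mathcal U=\sum_k\mathcal U_k\subset\mathbb R^N$ and $\mathcal V=\sum_k\mathcal V_k\subset\mathbb R^T$. Each has dimension at most $d-1$, and both are independent of copy $0$.

**Step 2: goodness-of-fit tests.** Define the candidate sets, which may be empty,
$$
\mathcal W_1=\{w\in\mathcal V:\ N^{1/4}(\varepsilon_1+\|w\|)\le K\rho,\ \ \varepsilon_2\|w\|\le K\rho\},
$$
$$
\mathcal W_2=\{w\in\mathcal U:\ T^{1/4}(\varepsilon_2+\|w\|)\le K\rho,\ \ \varepsilon_1\|w\|\le K\rho\},
$$
and the statistics
$$
D_1(w)=\|G_0-Z_0w\|^2-N(\varepsilon_1^2+\|w\|^2),\qquad
D_2(w)=\|H_0-Z_0^\top w\|^2-T(\varepsilon_2^2+\|w\|^2).
$$
The terms in $\|w\|^2$ account for the noise in the operator. If $\min_{\mathcal W_1}D_1\le2\Delta^2$, take a minimizer $w$ and output $\hat\psi=H_0^\top w$. Otherwise, if $\min_{\mathcal W_2}D_2\le2\Delta^2$, take a minimizer $w$ and output $\hat\psi=G_0^\top w$.

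**Step 3: spectral cut-off.** If every candidate is rejected, compute the singular value decomposition $P_{\mathcal U}Z_0P_{\mathcal V}=\sum_j\hat b_j\hat u_j\hat v_j^\top$ and output
$$
\hat\psi=\sum_{j:\ \hat b_j>\gamma}\frac{\langle G_0,\hat u_j\rangle\langle H_0,\hat v_j\rangle}{\hat b_j}.
$$

**Remark 3.1.** The cut-off $\gamma$ is the noise level of the compressed operator, and it does not depend on $N$ or $T$. Step 1 is a noisy block version of the Golub–Kahan iteration [13]. Kong and Valiant [16] used products of independent noisy matrices to estimate a functional of an operator that cannot itself be estimated. For fixed $r$, our procedure needs $O(NT)$ operations and two quadratic minimizations over balls of bounded dimension.

### 3.3 A Non-Asymptotic Upper Bound

**Proposition 3.2.** *If $\operatorname{rank}B\le r$, the estimator of Section 3.2 satisfies $\mathbb P(|\hat\psi-\psi|>5\gamma K^2\rho)\le\alpha/2$.*

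The proof, in Section 6.2.2, rests on a dichotomy (Lemma 6.3). Either a short candidate solves one of the two inverse problems approximately, and Step 2 finds such a candidate. Or both problems have exact solutions in the compressed spaces whose norms have product $O(\rho)$, and Step 3 succeeds.

### 3.4 Upper Bound: Unrestricted Rank

Here one copy of (3.1) is enough. By transposition we may assume $N\ge T$. We use a ridge version of corrected least squares [12]:
$$
F=Z^\top Z-NI+4\gamma_0^2\Lambda^2I,\qquad\hat\psi=H^\top F^{-1}Z^\top G. \tag{3.4}
$$
We set $\hat\psi=0$ if $F$ is singular.

**Proposition 3.3.** *There are constants $\gamma_0$ and $C$, depending only on $\alpha$, such that for every $B$ the estimator (3.4) satisfies $\mathbb P\big(|\hat\psi-\psi|>C(\Lambda\vee\varepsilon_1\varepsilon_2)\big)\le\alpha/2$.*

See Section 6.2.3 for the proof.

## 4 Lower Bounds on the Minimax Separation Radius

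### 4.1 A Panel without Factors

**Proposition 4.1.** *For every $r$, $\mathrm{sep}_r\ge(1-2\alpha)\sigma\mathcal R_1$.*

### 4.2 A Chain of Weak Factors

For the other two terms we make the operator random. Each factor is supported on its own group of units and periods, with random signs. The groups form a chain that leads from the treated periods to the treated units. The rank constraint fixes the sign of $M$ on the treated block, but the data carry that sign only along paths of length at least $2r+1$. We bound the information in these paths by the percolation method of [2], [20].

**Proposition 4.2.** *Let $r$ be finite, $N\wedge T\ge2r$ and $\mathcal R>\mathcal R_1$. Then*
$$
\mathrm{sep}_r\ge\frac{1-2\alpha}{8r^2}\,\sigma\mathcal R .
$$

Both propositions are proved in Section 6.3.

### 4.3 A Combined Lower Bound

Propositions 4.1 and 4.2 together give the lower bound in Theorem 2.1(i).

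**Remark 4.1.** The constructions have constant treatment effects, no additive effects, and weights with $0\le\omega_i\le2/N$ and $0\le\nu_t\le2/T$. Theorem 2.1 therefore also holds under the convex hull assumption of classical synthetic control. The dependence of the exponent on $r$ resembles the dependence on the number of components in the estimation of finite mixtures [21].

## 5 Concluding Remarks

For a fixed number of factors, Theorem 2.1 gives the exact order of the loss caused by weak factors. Several questions remain.

- **Growing rank.** For $r=\infty$ our bounds differ by a factor of at most $\ln^2(NT)$. We have not closed this gap, nor tried to optimize any constant.
- **Noise.** The upper bounds use independent Gaussian errors of known variance. The lower bounds apply to every error class that contains this one, but serial correlation or an unknown variance may make the rate slower.
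- **Adaptivity.** The estimator uses $r$ and $\kappa$. We do not address adaptation to these quantities or to the actual strength of the factors.

## 6 Appendix: Proofs

### 6.1 Useful Lemmas

Call $\mathbb R^T$ *side 1* and $\mathbb R^N$ *side 2*. Define
$$
\rho_0=\rho\wedge\Lambda,\qquad\theta_1=\sqrt N/\rho_0,\qquad\theta_2=\sqrt T/\rho_0,\qquad e_p=\varepsilon_p\vee\theta_p^{-1}\quad(p=1,2).
$$
For $k\ge0$, let
$$
\lambda_1(k)=e_1\,\theta_1\theta_2\theta_1\cdots,\qquad\lambda_2(k)=e_2\,\theta_2\theta_1\theta_2\cdots,
$$
each with $k$ alternating factors after $e_p$. We assign $\lambda_p(k)$ to side $p$ if $k$ is even, and to the other side if $k$ is odd. These numbers will bound the norms of vectors after $k$ noisy multiplications.

Given integers $k_1,k_2\ge0$, let $L_p$ be the largest number assigned to side $p$ among $\lambda_1(0),\dots,\lambda_1(k_1)$ and $\lambda_2(0),\dots,\lambda_2(k_2)$. In particular $L_p\ge\varepsilon_p\ge1$.

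**Lemma 6.1.** *Every $\lambda_p(k)$ is at least $1$. There are $k_1,k_2\ge0$ with $k_1+k_2=2r$ and $L_1L_2\le\rho$.*

*Proof.* Since $\theta_1\theta_2=\Lambda^2/\rho_0^2\ge1$, we have $\lambda_p(k+2)\ge\lambda_p(k)$. Also $e_p\ge1$ and $e_p\theta_p\ge1$. This proves the first claim.

Let $k_1$ be the largest integer in $[0,2r]$ such that $k_1=0$ or $\lambda_1(k_1-1)\le\lambda_2(2r-k_1)$, and let $k_2=2r-k_1$. If $k_2\ge1$, maximality gives $\lambda_2(k_2-1)<\lambda_1(k_1)$. As $k_1$ and $k_2$ have the same parity, $\lambda_1(k_1)$ and $\lambda_2(k_2)$ lie on opposite sides. By the preceding inequalities, each is the largest on its side. Hence
$$
L_1L_2=\lambda_1(k_1)\lambda_2(k_2)=e_1e_2(\theta_1\theta_2)^r
=\max\Big\{\varepsilon_1\varepsilon_2,\ \frac{\varepsilon_1\rho_0}{\sqrt T},\ \frac{\varepsilon_2\rho_0}{\sqrt N}\Big\}\Big(\frac\Lambda{\rho_0}\Big)^{2r},
$$
where we used $(\theta_1\theta_2)^{-1}\le1\le\varepsilon_1\varepsilon_2$.

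If $\rho\le\Lambda$, the right side is at most $\rho$ by the second and third terms of (3.3) and the identity $\Lambda^2=\sqrt{NT}$. If $\rho>\Lambda$, it is at most $\varepsilon_1\varepsilon_2\vee\Lambda\le\rho$, because $\varepsilon_1\le\sqrt T$ and $\varepsilon_2\le\sqrt N$. $\square$

Fix these $k_1,k_2$. On each side, let $\Pi$ be the projection onto the span of the singular vectors of $B$ with non-zero singular values. Its rank is at most $r$.

For $1\le k\le2r$, let $\Gamma_k=[\xi_k,\ \Xi_kV]$, where the columns of $V$ form an orthonormal basis of $\mathcal V_{k-1}$. Define $\Gamma_0$ in the same way, with $\mathcal V$ in place of $\mathcal V_{k-1}$. For $c\in\mathbb R$ and $w$ in the corresponding space,
$$
c\,\varepsilon_1\xi_k+\Xi_kw=\Gamma_k\beta\quad\text{for some $\beta$ with}\quad\|\beta\|^2=c^2\varepsilon_1^2+\|w\|^2. \tag{6.1}
$$

Let $\mathcal E$ be the event on which, for all $0\le k\le2r$,
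$$
\|\Gamma_k\|\le\gamma\sqrt N,\qquad\|\Pi\Gamma_k\|\le\gamma,\qquad\|\Gamma_k^\top\Gamma_k-NI\|\le\gamma^2\sqrt N,\qquad\|P_{\mathcal U}\Gamma_0\|\le\gamma, \tag{6.2}
$$
and the same inequalities hold with $(\xi_k,\Xi_k,\mathcal V_{k-1},\mathcal V,\mathcal U,N)$ replaced by $(\eta_k,\Xi_k^\top,\mathcal U_{k-1},\mathcal U,\mathcal V,T)$.

**Lemma 6.2.** $\mathbb P(\mathcal E^c)\le\alpha/2$.

*Proof.* The spaces used with copy $k$ are independent of that copy. Given these spaces, $\Gamma_k$ is a standard Gaussian matrix with at most $d$ columns. Therefore each of
$$
\|\Gamma_k\|_F^2/N,\qquad\|\Pi\Gamma_k\|_F^2,\qquad\|\Gamma_k^\top\Gamma_k-NI\|_F/\sqrt N,\qquad\|P_{\mathcal U}\Gamma_0\|_F^2
$$
has mean at most $d^2$. For the third, use $\mathbb E\|\Gamma_k^\top\Gamma_k-NI\|_F^2\le Nd(d+1)$. There are $12r+8\le20r$ conditions in total. By Markov's inequality, $\mathbb P(\mathcal E^c)\le20rd^2/\gamma^2=\alpha/2$. $\square$

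**Lemma 6.3.** *On $\mathcal E$, at least one of the following holds.*

*(a) Some $w\in\mathcal W_1$ satisfies $\|B(w-v)\|\le\Delta$.*

*(b) Some $w\in\mathcal W_2$ satisfies $\|B^\top(w-u)\|\le\Delta$.*

*(c) There are $\bar v\in\mathcal V$ and $\bar u\in\mathcal U$ with*
$$
B\bar v=Bv,\qquad B^\top\bar u=B^\top u,\qquad\varepsilon_1+\|\bar v\|\le KL_1,\qquad\varepsilon_2+\|\bar u\|\le KL_2 .
$$

*Proof.* **A linear recursion.** Put $s=\gamma K\rho$. Let $p(j)=1$ for even $j$ and $p(j)=2$ for odd $j$. The set
$$
\mathcal I=\{j\ge0:\ j\le k_{p(j)}\}\subset\{0,\dots,2r\}
$$
has $\lfloor k_1/2\rfloor+1+\lceil k_2/2\rceil=r+1$ elements.

Let $c=(c_0,\dots,c_{2r})$ be supported on $\mathcal I$. Set $w_{2r}=0$. For $j=2r,\dots,1$, with $k=2r+1-j$, define
$$
w_{j-1}=\begin{cases}(c_jG_k+Z_kw_j)/s,& j\text{ even},\\ (c_jH_k+Z_k^\top w_j)/s,& j\text{ odd}.\end{cases}
$$
Then $w_j\in\mathcal V_{2r-j}$ for even $j$, and $w_j\in\mathcal U_{2r-j}$ for odd $j$.

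For even $j$, write $h_j=w_j+c_jv$ and $B_j=B$. For odd $j$, write $h_j=w_j+c_ju$ and $B_j=B^\top$. Put $n_j=\varepsilon_{p(j)}|c_j|+\|w_j\|$. By (6.1) and (6.2), for all $c$ simultaneously and $1\le j\le2r$,
$$
s\,w_{j-1}=B_jh_j+g_j,\qquad\|\Pi g_j\|\le\gamma n_j,\qquad\|g_j\|\le s\,\theta_{p(j)}n_j. \tag{6.3}
$$
The last inequality uses $s\ge\gamma\rho_0$.

The map $c\mapsto\Pi h_0$ is linear, from a space of dimension $r+1$ to one of dimension at most $r$. We may therefore choose $c$ with
$$
\Pi h_0=0,\qquad\max_j|c_j|=1 .
$$
Let $\delta=\gamma\max_jn_j/s$.

**The components in the range of $\Pi$.** Write $\Pi=\Pi^-+\Pi^+$, where $\Pi^-$ corresponds to singular values in $(0,s]$ and $\Pi^+$ to those above $s$. The map $B_j/s$ is a contraction on the range of $\Pi^-$ and an expansion on the range of $\Pi^+$. Since $\|h_j-w_j\|\le1$, (6.3) gives
$$
\|\Pi^-h_{j-1}\|\le\|\Pi^-h_j\|+1+\delta,\qquad
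\|\Pi^+h_j\|\le\|\Pi^+h_{j-1}\|+1+\delta .
$$
Iterate the first inequality downwards from $\|h_{2r}\|\le1$, and the second upwards from $\Pi^+h_0=0$. Adding the results gives $\|\Pi h_j\|\le(2r+1)(1+\delta)$. Hence
$$
\|\Pi w_j\|\le A:=(2r+2)(1+\delta)\quad\text{for all }j. \tag{6.4}
$$
This bound does not involve the singular values of $B$.

**The full norms.** We have $(I-\Pi)w_{j-1}=(I-\Pi)g_j/s$. By (6.3) and (6.4),
$$
n_{j-1}\le\varepsilon_{p(j-1)}|c_{j-1}|+A+\theta_{p(j)}n_j. \tag{6.5}
$$
Let $j^*=\max\mathcal I$. For $j>j^*$ we have $n_j=0$, and we put $m_j=0$. For $j\le j^*$ put
$$
m_j=\max_{i\in\mathcal I,\ i\ge j}\lambda_{p(i)}(i-j).
$$
Each number in this maximum is assigned to side $p(j)$, and $i-j\le k_{p(i)}$. Hence, for $j\le j^*$,
$$
1\le m_j\le L_{p(j)}\le\rho,\qquad\varepsilon_{p(j)}|c_j|\le m_j,\qquad\theta_{p(j)}m_j\le m_{j-1}\ \text{ if }j\ge1. \tag{6.6}
$$
Downward induction in (6.5), starting from $n_{j^*}=\varepsilon_{p(j^*)}|c_{j^*}|$, yields
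$$
n_j\le(2r+1-j)(1+A)\,m_j\le\tfrac12K(1+\delta)\,m_j .
$$
Since $m_j\le\rho$ and $s=\gamma K\rho$, this implies $\delta\le(1+\delta)/2$. Thus $\delta\le1$, and
$$
n_j\le Km_j,\qquad\|B_jh_j\|\le s(A+\delta)\le Ks=\Delta\quad(j\ge1\text{ in the second bound}). \tag{6.7}
$$
The second bound follows by applying $\Pi$ to the identity in (6.3).

**Conclusion.** Choose $j$ with $|c_j|=1$. After changing the sign of $c$ if necessary, $c_j=-1$.

Suppose that $j\ge2$ is even. Then $h_j=w_j-v$, so $\|B(w_j-v)\|\le\Delta$. By (6.6) and (6.7),
$$
\varepsilon_1+\|w_j\|=n_j\le K\min(L_1,\ L_2/\theta_1).
$$
Lemma 6.1 now gives
$$
\sqrt N\,n_j^2\le K^2\rho_0L_1L_2\le K^2\rho^2,\qquad\varepsilon_2\|w_j\|\le KL_1L_2\le K\rho .
$$
Hence $w_j\in\mathcal W_1$ and (a) holds. If $j$ is odd, the same computation gives (b).

If $j=0$, then $\Pi(w_0-v)=0$. So $\bar v=w_0$ satisfies $B\bar v=Bv$ and $\varepsilon_1+\|\bar v\|=n_0\le KL_1$.

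Finally, repeat the argument with the two sides exchanged, including $k_1$ and $k_2$. It produces (a), (b), or the vector $\bar u$. If neither (a) nor (b) holds, we obtain both $\bar v$ and $\bar u$, which is (c). $\square$

The next lemma is the Gaussian case of the bound in [2]; see also [20]. We include a proof.

**Lemma 6.4.** *Let the vertices of a finite graph carry independent uniform signs. For each edge $e$, let $\chi_e$ be the product of the signs at its ends, and observe $X_e=\vartheta_e\chi_e+\zeta_e$, with independent standard Gaussian noises. Let $S$ be the product of the signs at two distinct vertices. Then $\mathbb E\big[\mathbb E(S\mid X)^2\big]$ is at most the probability that these vertices are connected when each edge is kept independently with probability $q_e=1\wedge\vartheta_e^2$.*

*Proof.* Consider one edge, with an arbitrary prior $\mathbb P(\chi_e=1)=\pi\in(0,1)$. Let $f_\pm$ be the densities of $\mathcal N(\pm\vartheta_e,1)$, and let $f=\pi f_++(1-\pi)f_-$. Cauchy–Schwarz gives $\pi(1-\pi)(\sqrt{f_+}+\sqrt{f_-})^2\le f$. Therefore
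$$
\frac{\operatorname{Var}\mathbb E(\chi_e\mid X_e)}{\operatorname{Var}\chi_e}
=\pi(1-\pi)\int\frac{(f_+-f_-)^2}{f}
\le\int\big(\sqrt{f_+}-\sqrt{f_-}\big)^2=2(1-e^{-\vartheta_e^2/2})\le\vartheta_e^2 .
$$
The ratio is also at most $1$, so it is at most $q_e$.

Let $\mathcal O$ denote the observations on the other edges, and write $\mathbb E(S\mid\mathcal O,\chi_e)=A_0+A_1\chi_e$, with $A_0,A_1$ functions of $\mathcal O$. Then $\mathbb E(S\mid\mathcal O,X_e)=A_0+A_1\mathbb E(\chi_e\mid\mathcal O,X_e)$. Applying the previous bound conditionally on $\mathcal O$,
$$
\mathbb E\big[\mathbb E(S\mid\mathcal O,X_e)^2\mid\mathcal O\big]\le\mathbb E(S\mid\mathcal O)^2+q_eA_1^2\operatorname{Var}(\chi_e\mid\mathcal O).
$$
The right side is the value obtained if $X_e$ is replaced by an observation that reveals $\chi_e$ with probability $q_e$ and nothing otherwise.

Make this replacement on every edge in turn. At the end, the conditional mean of $S$ is $\pm1$ if revealed edges connect the two vertices. Otherwise it is $0$, since flipping all signs in the component of one vertex preserves the data and changes $S$. $\square$

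### 6.2 Non-Asymptotic Upper Bounds

#### 6.2.1 Proof of Proposition 3.1

Let $Y^{00}$ and $M^{00}$ be the upper left $N\times T$ blocks. Let $Y^{01}\in\mathbb R^N$ contain the averages of the control units over $t>T$. Let $Y^{10}\in\mathbb R^T$ contain the averages of the treated units at each $t\le T$. Let the columns of $O_N$ and $O_T$ be orthonormal bases of $\mathbf 1^\perp$ in $\mathbb R^N$ and $\mathbb R^T$. Put
$$
Z=\frac{O_N^\top Y^{00}O_T}{\sigma},\qquad
G=\frac{\sqrt T}{\kappa\sigma}O_N^\top\Big(Y^{01}-\frac{Y^{00}\mathbf 1}T\Big),\qquad
H=\frac{\sqrt N}{\kappa\sigma}O_T^\top\Big(Y^{10}-\frac{(Y^{00})^\top\mathbf 1}N\Big).
$$
The additive effects cancel. By (2.2), $\nu-\mathbf 1/T=O_TO_T^\top\nu$, and likewise for $\omega$. By (2.1), the three means are thus $B$, $Bv$ and $B^\top u$, where
$$
B=O_N^\top M^{00}O_T/\sigma,\qquad v=\sqrt T\,O_T^\top\nu/\kappa,\qquad u=\sqrt N\,O_N^\top\omega/\kappa .
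$$
Both $u$ and $v$ have norm at most $1$.

The noise entries are orthogonal linear functionals of $\zeta$, hence independent. Those of $Z$ have variance $1$. Those of $G$ have variance $\kappa^{-2}(T/T_1+1)\le\varepsilon_1^2$, and those of $H$ have variance at most $\varepsilon_2^2$. Pad $B$ with a zero row and column, pad $u,v$ with zeros, and add simulated noise. This gives exactly (3.1). Moreover,
$$
\mathbb E\hat\tau_{\rm did}-\tau=\Big(\omega-\frac{\mathbf 1}N\Big)^{\!\top}M^{00}\Big(\nu-\frac{\mathbf 1}T\Big)=\frac{\kappa^2\sigma}{\sqrt{NT}}\,u^\top Bv,
$$
and $\operatorname{Var}\hat\tau_{\rm did}=\sigma^2(N_1^{-1}+N^{-1})(T_1^{-1}+T^{-1})\le4\sigma^2\mathcal R_1^2$.

To obtain $m$ copies we use Gaussian sample splitting, as in [19]. Given an entry $X\sim\mathcal N(x,\varsigma^2)$, simulate independent standard Gaussian variables $z_1,\dots,z_m$, with average $\bar z$. The variables $X/\sqrt m+\varsigma(z_l-\bar z)$ are uncorrelated, hence independent, with law $\mathcal N(x/\sqrt m,\varsigma^2)$. Apply this to every entry and rename $B/\sqrt m$ as $B$. $\square$

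#### 6.2.2 Proof of Proposition 3.2

By Lemma 6.2 it suffices to show that $|\hat\psi-\psi|\le5\Delta$ on $\mathcal E$.

**The tests.** Let $w\in\mathcal W_1$ and $z=B(v-w)$. By (6.1), $G_0-Z_0w=z+\Gamma_0\beta$, with $\|\beta\|^2=\varepsilon_1^2+\|w\|^2$. Since $z=\Pi z$,
$$
D_1(w)-\|z\|^2=2z^\top\Pi\Gamma_0\beta+\beta^\top(\Gamma_0^\top\Gamma_0-NI)\beta .
$$
The definition of $\mathcal W_1$ gives $\sqrt N\|\beta\|^2\le K^2\rho^2$. So (6.2) yields
$$
\big|D_1(w)-\|z\|^2\big|\le\tfrac12\|z\|^2+3\gamma^2\sqrt N\|\beta\|^2\le\tfrac12\|z\|^2+\tfrac12\Delta^2 .
$$
Thus a candidate with $\|z\|\le\Delta$ is accepted, and an accepted candidate has $\|z\|\le\sqrt5\,\Delta$. For an accepted candidate,
$$
|H_0^\top w-\psi|\le|u^\top z|+\varepsilon_2\|P_{\mathcal V}\eta_0\|\,\|w\|\le\sqrt5\,\Delta+\gamma K\rho\le5\Delta .
$$
The same argument applies to $D_2$.

**The cut-off.** If Step 3 is reached, alternatives (a) and (b) of Lemma 6.3 fail, so (c) holds. In particular $\psi=\bar u^\top B\bar v$. Put $\tilde Z=P_{\mathcal U}Z_0P_{\mathcal V}$. By (6.1) and (6.2),
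$$
P_{\mathcal U}G_0=\tilde Z\bar v+g,\qquad P_{\mathcal V}H_0=\tilde Z^\top\bar u+g',\qquad\|g\|\le\gamma KL_1,\qquad\|g'\|\le\gamma KL_2 .
$$
Let $\tilde Z_\gamma$ be the part of $\tilde Z$ with singular values above $\gamma$, and let $\tilde Z_\gamma^+$ be its pseudo-inverse. Then
$$
\hat\psi=\bar u^\top\tilde Z_\gamma\bar v+\bar u^\top\tilde Z\tilde Z_\gamma^+g+g'^\top\tilde Z_\gamma^+\tilde Z\bar v+g'^\top\tilde Z_\gamma^+g .
$$
We have $\|\tilde Z_\gamma-P_{\mathcal U}BP_{\mathcal V}\|\le2\gamma$ and $\|\tilde Z_\gamma^+\|\le1/\gamma$, while $\tilde Z\tilde Z_\gamma^+$ and $\tilde Z_\gamma^+\tilde Z$ are projections. By Lemma 6.1,
$$
|\hat\psi-\psi|\le(2+1+1+1)\,\gamma K^2L_1L_2\le5\Delta.\qquad\square
$$

#### 6.2.3 Proof of Proposition 3.3

For an $a\times b$ standard Gaussian matrix with $a\ge b$, all singular values lie within $\sqrt b+x$ of $\sqrt a$, with probability at least $1-2e^{-x^2/2}$ [11, Theorem II.13]. Here $\operatorname{rank}\Pi\le T\le\Lambda^2\le N$. Put $\Omega=\Xi^\top\Xi-NI$. We can thus choose $\gamma_0=\gamma_0(\alpha)\ge1$ so that, with probability at least $1-\alpha/4$,
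$$
\|\Pi\Xi\|\le\gamma_0\Lambda,\qquad\|\Omega\|\le\gamma_0^2\Lambda^2 .
$$
Condition on a value of $Z$ in this event. Since $2|w^\top B^\top\Xi w|\le\frac12\|Bw\|^2+2\gamma_0^2\Lambda^2\|w\|^2$, we have $F\succeq\frac12B^\top B+\gamma_0^2\Lambda^2I$. Also $Z^\top Z\preceq F+NI$. Hence
$$
\|F^{-1/2}\|\le\frac1{\gamma_0\Lambda},\qquad\|BF^{-1/2}\|^2\le2,\qquad\|ZF^{-1/2}\|^2\le\frac{2N}{\Lambda^2}.
$$
Let $\hat v=F^{-1}Z^\top G$. The identity $Z^\top B=F-4\gamma_0^2\Lambda^2I-\Omega-B^\top\Pi\Xi$ gives
$$
\hat v-v=F^{-1/2}g+\varepsilon_1F^{-1}Z^\top\xi,
$$
where $g=-F^{-1/2}(4\gamma_0^2\Lambda^2I+\Omega+B^\top\Pi\Xi)v$ satisfies $\|g\|\le7\gamma_0\Lambda$. Using $\varepsilon_1^2N\le\Lambda^4=NT$, we obtain
$$
\mathbb E\big[(u^\top B(\hat v-v))^2\mid Z\big]\le98\gamma_0^2\Lambda^2+\frac{4\varepsilon_1^2N}{\Lambda^2}\le102\gamma_0^2\Lambda^2,
$$
$$
\mathbb E\big[\|\hat v\|^2\mid Z\big]\le64+\frac{2\varepsilon_1^2NT}{\Lambda^4}\le66\,\varepsilon_1^2 .
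$$
Now $\hat\psi-\psi=u^\top B(\hat v-v)+\varepsilon_2\eta^\top\hat v$, and $\eta$ is independent of $(Z,\xi)$. The conditional mean squared error is therefore at most $102\gamma_0^2\Lambda^2+66\varepsilon_1^2\varepsilon_2^2$. Markov's inequality completes the proof. $\square$

### 6.3 Non-Asymptotic Lower Bounds

We use a standard fact. If two mixtures, supported on $H_0$ and $H_1$, are at total variation distance less than $1-2\alpha$, then no test has both errors at most $\alpha$. All additive effects are set to zero.

#### 6.3.1 Proof of Proposition 4.1

Take $M=0$, with uniform weights. Compare $\tau_{it}\equiv0$ with $\tau_{it}\equiv(1-2\alpha)\sigma\mathcal R_1$. By Pinsker's inequality, the total variation distance is at most $(1-2\alpha)/2$. $\square$

#### 6.3.2 Proof of Proposition 4.2

The number $\mathcal R_2$ is a weighted geometric mean of $\mathcal R_1$ and $(NT)^{-1/4}$, and $\mathcal R_3\le(NT)^{-1/4}$. So the assumption $\mathcal R>\mathcal R_1$ implies $\mathcal R^4NT\le1$. Put $c=(1-2\alpha)/2$, and define $\mu>0$ by $4\mu^2=c\mathcal R^2$.

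**The prior.** Form $r$ groups of control units, each made of $\lfloor N/(2r)\rfloor$ pairs. Give each pair an independent uniform sign. One unit $i$ of the pair has $x_i$ equal to this sign, and the other has the opposite value. Leftover units have $x_i=0$ and are placed in any group.

With $g(i)$ the group of $i$ and $\mathbf e_1,\dots,\mathbf e_r$ the standard basis of $\mathbb R^r$, set $\ell_i=x_i\mathbf e_{g(i)}$. Do the same for the first $T$ periods, obtaining signs $y_t$, groups $g'(t)$ and factors $f_t=y_t\mathbf e_{g'(t)}$.

Draw two further uniform signs $x_*,y_*$. For $i>N$ and $t>T$ set
$$
\ell_i=\pi_1x_*a,\qquad f_t=\pi_2y_*b,\qquad a_k=(-1)^{r-k},\qquad b_k=(-1)^{k-1},
$$
where $\pi_1=\frac2N\lfloor\frac N{2r}\rfloor$ and $\pi_2=\frac2T\lfloor\frac T{2r}\rfloor$ belong to $[\frac1{2r},1]$.

Let $J$ be the $r\times r$ matrix with ones on the diagonal and the subdiagonal, and zeros elsewhere. Define
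$$
M_{it}=\sigma\mu\,\ell_i^\top Jf_t .
$$
This matrix has rank at most $r$. The weights
$$
\omega_i=\frac{1+x_*a_{g(i)}x_i}N,\qquad\nu_t=\frac{1+y_*b_{g'(t)}y_t}T
$$
sum to one because of the pairing. They lie in $[0,2/N]$ and $[0,2/T]$, so (2.2) holds. They satisfy $\sum_{i\le N}\omega_i\ell_i=\pi_1x_*a$ and $\sum_{t\le T}\nu_tf_t=\pi_2y_*b$, so (2.1) holds.

Since $Jb=\mathbf e_1$ and $J^\top a=\mathbf e_r$,
$$
\frac{M_{it}}{\sigma\mu}=\begin{cases}
x_iy_t\,\mathbf 1\{g(i)-g'(t)\in\{0,1\}\},& i\le N,\ t\le T,\\
\pi_2\,x_iy_*\,\mathbf 1\{g(i)=1\},& i\le N,\ t>T,\\
\pi_1\,x_*y_t\,\mathbf 1\{g'(t)=r\},& i>N,\ t\le T,\\
(-1)^{r-1}\pi_1\pi_2\,S,& i>N,\ t>T,
\end{cases}
$$
where $S=x_*y_*$. Take the constant treatment effect
$$
\tau=\sigma\mu\pi_1\pi_2\big[1-(-1)^{r-1}S\big].
$$
The law of the treated block then does not depend on the signs. According to the value of $S$, the effect $\tau$ equals $0$ or
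$$
2\sigma\mu\pi_1\pi_2\ge\frac{\sqrt c\,\sigma\mathcal R}{4r^2}\ge\frac{1-2\alpha}{8r^2}\,\sigma\mathcal R .
$$

**The information about $S$.** Consider the graph whose vertices are the pairs, together with $x_*$ and $y_*$. Arrange them in the layers
$$
y_*,\quad\text{unit group }1,\quad\text{period group }1,\quad\text{unit group }2,\quad\dots,\quad\text{period group }r,\quad x_*,
$$
and join all vertices in consecutive layers.

Each informative entry of $Y$ belongs to one edge. Its mean is a known multiple of the product of the signs at the ends of that edge. By sufficiency, we are in the setting of Lemma 6.4. An interior edge has four entries, so $\vartheta_e^2=4\mu^2=c\mathcal R^2$. Edges at $y_*$ and at $x_*$ are kept with probabilities at most
$$
q=1\wedge cT_1\mathcal R^2\qquad\text{and}\qquad q'=1\wedge cN_1\mathcal R^2,
$$
respectively.

A self-avoiding path from $y_*$ to $x_*$ visits $l$ unit pairs and $l$ period pairs, for some $l\ge r$. It uses $2l-1$ interior edges. There are at most $(NT)^l$ such paths. Since $c^2\mathcal R^4NT\le1/4$, Lemma 6.4 gives
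$$
\mathbb E\big[\mathbb E(S\mid Y)^2\big]\le qq'\sum_{l\ge r}(NT)^l(c\mathcal R^2)^{2l-1}\le\tfrac43\,qq'\,(NT)^r(c\mathcal R^2)^{2r-1}.
$$

- If $\mathcal R=\mathcal R_2$, use $qq'\le c^2N_1T_1\mathcal R^4$. The bound becomes $\frac43c^{2r+1}$.
- If $\mathcal R=\mathcal R_3$, use $qq'\le c(N_1\wedge T_1)\mathcal R^2$. The bound becomes $\frac43c^{2r}$.

In both cases it is at most $\frac43c^2$. The total variation distance between the laws of $Y$ given $S=1$ and given $S=-1$ equals $\mathbb E|\mathbb E(S\mid Y)|$. It is therefore at most $2c/\sqrt3<1-2\alpha$. $\square$

### 6.4 Proofs of Theorem 2.1 and Corollary 2.1

By Proposition 3.1 and Chebyshev's inequality, $|\hat\tau_{\rm did}-\mathbb E\hat\tau_{\rm did}|\le2\sigma\mathcal R_1\sqrt{2/\alpha}$ with probability at least $1-\alpha/2$. Combine this with (3.2). Proposition 3.2, with $m=2r+1$, gives the upper bound in (i). Proposition 3.3, with $m=1$, gives the upper bound in (ii).

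The lower bound in (i) follows from Propositions 4.1 and 4.2. For (ii), apply it with $r=\lceil\ln(NT)\rceil\le2\ln(NT)$. For this $r$ we have $\mathcal R_3\ge e^{-1/4}(NT)^{-1/4}$. Since $\Theta_r\subset\Theta_\infty$, combining with Proposition 4.1 proves the claim.

For the corollary, note that $\Theta_1\subset\Theta_r\subset\Theta_\infty$. If $N_1T_1=O(\sqrt{NT})$, part (ii) gives the oracle rate. Conversely, for $r=1$ we have $\mathcal R_2/\mathcal R_1=(N_1T_1/\sqrt{NT})^{1/3}$. By part (i), the oracle rate requires this ratio to stay bounded. $\square$
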